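\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{keythm}{Theorem \ref{converse}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{definition}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\g}{\mathfrak{g}}
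\newcommand{\Cas}{\mathcal{C}}
\newcommand{\bs}{\backslash}

\title{Holomorphic twists and quintic automorphic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse theorem for $\GL_5$ over $\Q$ in which the only twists are by holomorphic newforms of large weight. It rests on test vectors at the real place, obtained by extending the product of a Whittaker character and a Schwartz function. As a consequence, we establish automorphic induction for the Hecke characters of any totally real quintic field, and base change to such a field for all cuspidal representations of $\GL_2$ and $\GL_3$. In particular, the four-dimensional Artin representation of a totally real quintic field with group $A_5$ or $S_5$ is automorphic.
\end{abstract}

\section{Introduction}

Base change and automorphic induction along cyclic extensions of number fields are due to Langlands \cite{L80} and Arthur--Clozel \cite{AC89}. For non-normal cubic extensions, Jacquet--Piatetski-Shapiro--Shalika obtained the induction of characters and base change for $\GL_2$ from converse theorems \cite{JPSS79,JPSS81}. Five is the first degree in which the Galois closure can be insoluble, and there the known cases come from modularity lifting theorems. Dieulefait \cite{D15} lifts holomorphic newforms of weight at least two to all totally real fields. Odd icosahedral representations are modular \cite{KW09}, which leads to Kim's examples of quintic induction \cite{K04}, and Calegari \cite{C13} treats certain $S_5$-extensions. In the last two works the quintic field has a single real place. These methods do not reach Maass forms, or Artin representations which are trivial on complex conjugation. A conditional approach through trace formulae is proposed in \cite{G12}.

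In this article, we settle the problem of automorphic induction for characters of totally real quintic fields, together with that of base change from $\Q$ to these fields in ranks two and three.

Let $\A$ be the ring of ad\`eles of $\Q$, and $F$ be a number field of degree five. For a Hecke character $\chi$ of $F$, let $I(\chi)$ be the irreducible admissible representation of $\GL_5(\A)$ whose Langlands parameter at each place $v$ is $\bigoplus_{w\mid v}\Ind_{F_w/\Q_v}\chi_w$. For an irreducible admissible representation $\tau$ of $\GL_m(\A)$, let $\tau_F$ be the representation of $\GL_m(\A_F)$ whose parameters are the restrictions of those of $\tau$.

\begin{mainthm}[Theorem \ref{main} and Corollary \ref{artin}]
Let $F$ be a totally real field of degree five.
\begin{enumerate}
\item For every Hecke character $\chi$ of $F$, the representation $I(\chi)$ is automorphic.
\item For every cuspidal automorphic representation $\tau$ of $\GL_2(\A)$ or $\GL_3(\A)$, the representation $\tau_F$ is automorphic.
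\item If the Galois closure of $F$ has group $A_5$ or $S_5$, the four-dimensional Artin representation with $L$-function $\zeta_F(s)/\zeta(s)$ corresponds to a cuspidal representation of $\GL_4(\A)$. In particular $\zeta_F(s)/\zeta(s)$ is entire.
\end{enumerate}
\end{mainthm}

To our knowledge, no insoluble Artin representation with totally real splitting field was previously known to be automorphic. We also obtain the automorphy of $\Sym^4\rho$ for every even icosahedral representation $\rho$ over $\Q$. We do not prove that $\rho$ itself is automorphic: the representations above do not separate the two classes of $5$-cycles in $A_5$.

By Dieulefait's theorem, $L(s,I(\chi)\times\tau)$ has the expected analytic properties when $\tau$ comes from a holomorphic newform. The converse theorem of Cogdell--Piatetski-Shapiro \cite{CPS99} asks for much more, namely cuspidal twists of all ranks up to three. Its variants \cite{CPS94,BK16} restrict the twists at finite places only. The bound $n/2$ of \cite[Section 8, Conjecture 1]{CPS99} still includes the Maass forms, whose base change is precisely what is missing.

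The idea which removes the Maass forms resembles a construction of Kurinczuk--Matringe \cite{KM18}. Over a $p$-adic field, and generalizing \cite[Proposition 9.1]{JPSS83}, they extend the product of a Whittaker function and a Schwartz function to a larger linear group \cite[Theorem 3.10]{KM18}. The Schwartz function acts as a cut-off on the characters of a unipotent radical \cite[Corollary 3.9]{KM18}, and the resulting test vectors single out one chosen constituent on the smaller group. We use a similar cut-off at the real place, to single out the discrete series of $\GL_2(\R)$. Their theorem does not apply there and the separation is only asymptotic, so we prove what we need in Section \ref{extension}. Our vectors are localized in the sense of Nelson--Venkatesh \cite{NV21}, to whom that point of view is due. The series that we compare are those of \cite{CPS99}, whose difference was studied by global methods in \cite{JLiu16}. The passage from rank two to rank three in Proposition \ref{plane} has a $p$-adic counterpart in the local converse theorem of Jacquet--Liu \cite{JLiu18} and Chai \cite{Ch19}.

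The outcome is the following converse theorem. The word \emph{nice} has its usual meaning, recalled in Section \ref{notation}, and $\mathcal T(k_0)$ is the set of unitary cuspidal representations of $\GL_2(\A)$ whose real component is a discrete series of weight at least $k_0$.

\begin{keythm}
Let $\Pi$ be an irreducible admissible representation of $\GL_5(\A)$ with automorphic central character and tempered local components, such that $\Pi_\infty$ is a unitary principal series and $\Pi_p$ is supercuspidal for some prime $p$. Suppose that, for some $k_0\geqslant2$, the function $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(k_0)$. Then there is a cuspidal automorphic representation with the same finite components and the same infinitesimal character as $\Pi$.
\end{keythm}

\section{Notation and Preliminaries}\label{notation}

We put $G_n=\GL_n$ and $G=G_5$, and embed $G_m$ in the upper left corner of $G$. Let $B_n$ be the upper triangular subgroup of $G_n$, $N_n$ its unipotent radical, $N=N_5$, and $Z$ the centre of $G$. We write $w_n$ for the antidiagonal permutation matrix, $E_{ij}$ for the elementary matrices, $e_1,\dots,e_5$ for the standard column vectors, and $\eta=(0,0,0,0,1)$. The stabilizers of $\eta$ and of $e_1$ in $G$ are denoted by $P$ and $P'$. A \emph{flag} will always mean a pair $(L,H)$ consisting of a line $L$ and a hyperplane $H\supseteq L$.

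Let $\psi$ be the character of $\Q\bs\A$ with $\psi_\infty(x)=e^{2\pi ix}$. We also view it as the character $u\mapsto\psi(\sum_i u_{i,i+1})$ of $N_n(\A)$. For an algebraic group $R$ we put $[R]=R(\Q)\bs R(\A)$, of volume one when $R$ is unipotent. The height of $g\in G(\A)$ is
\[\|g\|=\prod_v\max_{i,j}\big(1,|g_{ij}|_v,|(g^{-1})_{ij}|_v\big).\]
The height of a rational subspace is that of its Pl\"ucker coordinates.

All $L$-functions of pairs are complete. As in \cite{CPS99}, we call $L(s,\Pi\times\tau)$ \emph{nice} if it and $L(s,\Pi^\vee\times\tau^\vee)$ continue to entire functions, bounded in vertical strips, such that
\[L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)L(1-s,\Pi^\vee\times\tau^\vee).\]

Until the end of Section \ref{section whittaker}, $\Pi=\Pi_\infty\otimes\Pi_\fin$ is an irreducible admissible representation of $G(\A)$ with tempered components. We assume that its central character $\omega$ is trivial on $Z(\Q)$, and that $\Pi_\infty$ is smoothly induced from a unitary character of a Borel subgroup. We write $W_\xi$ for the $\psi$-Whittaker function of a vector $\xi$, and fix $\xi_0\in\Pi_\fin$ with $W_{\xi_0}(1)\neq0$. Following \cite{CPS94}, we set
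\[U(\xi)=\sum_{\gamma\in N(\Q)\bs P(\Q)}W_\xi(\gamma),\qquad V(\xi)=\sum_{\gamma\in N(\Q)\bs P'(\Q)}W_\xi(\gamma).\]

\begin{lemma}\label{bound}
For every large $\sigma$, there are $A>0$ and a continuous seminorm $\nu$ on $\Pi_\infty$ such that
\[\sum_{\gamma\in N(\Q)\bs P(\Q)}|W_{\xi_\infty\otimes\xi_0}(\gamma pg)|\leqslant\nu(\xi_\infty)\|g\|^A|\det p|^{-\sigma}\]
for all $\xi_\infty\in\Pi_\infty$, $p\in P(\A)$ and $g\in G(\A)$. The same holds for $P'$, with $|\det p|^{\sigma}$ on the right.
\end{lemma}

\begin{proof}
We may take $p\in G_4(\A)$ and sum over $N_4(\Q)\bs G_4(\Q)$. If $\diag(a_1,\dots,a_5)$ is the torus part of an Iwasawa decomposition of $x\in G(\A)$, put $h_i(x)=\log|a_i/a_{i+1}|$. We sum the usual gauge estimates (\cite[Sections 2 and 12]{JPSS79}, \cite[Section 3]{J09}) over the diagonal matrices $t\in G_4(\Q)$. This gives a constant $c$ and, for every large $M$, a continuous seminorm $\nu_M$ with
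\[\sum_t|W_{\xi_\infty\otimes\xi_0}(tx)|\leqslant\nu_M(\xi_\infty)\exp\sum_{i=1}^4\big(c|h_i(x)|-M\max(h_i(x),0)\big).\]
We have $h_i(\gamma pg)=h_i(\gamma p)+O(1+\log\|g\|)$ and $\sum_i i\,h_i(\gamma p)=\log|\det p|$. With $M=5\sigma$, the series is therefore at most
\[\nu(\xi_\infty)\|g\|^A|\det p|^{-\sigma}\sum_{\gamma\in B_4(\Q)\bs G_4(\Q)}\exp\Big(-(\sigma-c)\sum_i|h_i(\gamma p)|\Big).\]
It remains to see that the number of $\gamma$ with $\sum_i|h_i(\gamma p)|\leqslant r$ is $e^{O(1+r)}$, uniformly in $p$. If there is one such $\gamma$, we can translate $p$ on the left by $G_4(\Q)$ to arrange that $\|p\|=e^{O(1+r)}$. Each $\gamma$ to be counted then satisfies $h_i(\gamma)=O(1+r)$ for all $i$. So the subspaces spanned by its last one, two and three rows have height $e^{O(1+r)}$, and they determine its coset. For $P'$, apply the result to $g\mapsto W(w_5{}^tg^{-1})$.
\end{proof}

Put $H_0=\ker\eta$. For a hyperplane $H$ and a line $L$ of $\Q^5$, we define
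\[U_H(\xi)=U(\gamma\xi)\ \text{ if }\gamma H=H_0,\qquad V_L(\xi)=V(\gamma\xi)\ \text{ if }\gamma L=\Q e_1,\]
where $\gamma\in G(\Q)$. The choice of $\gamma$ does not matter, and for all $\gamma\in G(\Q)$ we have
\begin{equation}\label{equivariance}
U_{\gamma H}(\gamma\xi)=U_H(\xi),\qquad V_{\gamma L}(\gamma\xi)=V_L(\xi).
\end{equation}
For a rational flag we put $D_{L,H}=U_H-V_L$, a linear form invariant under the stabilizer of the flag in $G(\Q)$. Finally, if $R$ is unipotent, $\theta$ is a character of $R(\A)$ trivial on $R(\Q)$, and $\ell$ is an $R(\Q)$-invariant linear form on $\Pi$, we write
\[\ell_\theta(\xi)=\int_{[R]}\ell(u\xi)\theta(u)^{-1}du.\]

\section{Whittaker functions and holomorphic twists}\label{section whittaker}

For a cuspidal $\Pi$, the form $U_H$ does not depend on $H$. We show that holomorphic twists are enough to make this true up to a very small error on suitable vectors, and then that such an approximate invariance produces a cusp form. Throughout this section we assume that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(k_0)$.

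\subsection{The functional equation as an orthogonality relation}

Let $L_0=\Q e_3$ and $D=D_{L_0,H_0}$. The unipotent radical $J$ of the stabilizer of $(L_0,H_0)$ is a Heisenberg group. Its off-diagonal entries lie in row $3$ and column $5$, and its centre is the root group of $E_{35}$. The group $G_2$ normalizes $J$ and fixes its character
\[\theta(u)=\psi(u_{34}+u_{45}).\]
Let $[G_2]^1$ be the subset of $[G_2]$ on which $|\det|=1$. We denote by $\mathcal H\subseteq L^2([G_2]^1)$ the orthogonal complement of the cusp forms belonging to the members of $\mathcal T(k_0)$. The Casimir operator
\[\Cas=(E_{11}-E_{22})^2+2E_{12}E_{21}+2E_{21}E_{12}\]
acts by $k(k-2)$ on the discrete series of $\SL_2(\R)$ of weight $k$, and by a non-positive scalar on the other irreducible unitary representations. Discrete series occur only in the cuspidal spectrum, so
\begin{equation}\label{casimir}
\Cas\leqslant k_0^2\quad\text{on }\mathcal H.
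\end{equation}
The next proposition is the inversion argument of \cite{CPS94,CPS99}, applied to one $\tau$ at a time. It is the only place where the hypothesis on $L$-functions is used.

\begin{prop}\label{orthogonality}
For every $\xi\in\Pi$, the function $h\mapsto D_\theta(h\xi)$ on $[G_2]^1$ is a smooth vector of $\mathcal H$.
\end{prop}

\begin{proof}
The groups $J$ and $G_2$ fix both $\eta$ and $e_3$. Hence the function and all its derivatives are bounded, by Lemma \ref{bound}. That lemma also justifies the unfoldings below.

For $z\in\A^2$ put $x(z)=1+z_1E_{31}+z_2E_{32}$. In $U_\theta(\xi)$, integration over column $5$ retains the terms $\gamma\in N_3(\Q)\bs G_3(\Q)$, and integration over the entry $(3,4)$ then retains those with $\gamma_{33}=1$. These are represented by the products $\gamma'x(z)$ with $\gamma'\in N_2(\Q)\bs G_2(\Q)$ and $z\in\Q^2$. The remaining integration gives
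\[U_\theta(\xi)=\sum_{\gamma\in N_2(\Q)\bs G_2(\Q)}\int_{\A^2}W_\xi(\gamma x(z))dz.\]
Let $\varphi$ be a cusp form in $\tau\in\mathcal T(k_0)$, with $\psi^{-1}$-Whittaker function $W_\varphi$. For $\mathrm{Re}(s)$ large we obtain
\begin{equation}\label{Uside}
\int_{[G_2]}U_\theta(h\xi)\varphi(h)|\det h|^{s-\frac12}dh=\Psi(s,W_\xi,W_\varphi),
\end{equation}
where
\[\Psi(s,W,W')=\int_{N_2(\A)\bs G_2(\A)}\int_{\A^2}W(hx(z))W'(h)|\det h|^{s-\frac32}dz\,dh.\]

Now put $w=\diag(I_2,w_3)$, $g^\iota=w\,{}^tg^{-1}w$ and $W^*(g)=W_\xi(w_5{}^tg^{-1}w)$. Since $w_5we_3=e_1$, we have
\[V_{L_0}(g\xi)=\sum_{\gamma\in N(\Q)\bs P(\Q)}W^*(\gamma g^\iota).\]
The function $W^*$ is a $\psi^{-1}$-Whittaker function. The involution $\iota$ preserves $J$, inverts $\theta$, and sends $h\in G_2$ to ${}^th^{-1}$. So for $\mathrm{Re}(s)$ very negative, the same computation gives
\begin{equation}\label{Vside}
\int_{[G_2]}(V_{L_0})_\theta(h\xi)\varphi(h)|\det h|^{s-\frac12}dh=\Psi(1-s,W^*,\widetilde W_\varphi),
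\end{equation}
with $\widetilde W_\varphi(h)=W_\varphi(w_2{}^th^{-1})$.

We may suppose that $\xi$ and $\varphi$ are pure tensors. The local factors of $\Psi$ are the Rankin--Selberg integrals for $G_5\times G_2$ of index $j=1$, and the dual index $5-2-1-j$ is again $1$. By \cite[Theorem 2.7]{JPSS83} and \cite[Section 2]{J09},
\[\frac{\Psi_v(1-s,W_v^*,\widetilde W_{\varphi,v})}{L(1-s,\Pi_v^\vee\times\tau_v^\vee)}=\varepsilon(s,\Pi_v\times\tau_v,\psi_v)\frac{\Psi_v(s,W_{\xi,v},W_{\varphi,v})}{L(s,\Pi_v\times\tau_v)}.\]
Both quotients are entire, of at most exponential growth in vertical strips, and equal to $1$ for almost all $v$. As $L(s,\Pi\times\tau)$ is nice, (\ref{Uside}) and (\ref{Vside}) continue to the same entire function, which is bounded in vertical strips by the Phragm\'en--Lindel\"of principle. Mellin inversion in the variable $|\det h|$ \cite[Lemma 11.3.1]{JL70} now yields $\int_{[G_2]^1}D_\theta(h\xi)\varphi(h)dh=0$.
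\end{proof}

\subsection{Extension and test vectors at the real place}\label{extension}

Let $\g=\mathfrak{gl}_5(\R)$ and $X_0=E_{21}+E_{32}+E_{43}+E_{54}$. For an integer $T\geqslant2$, put $a_T=\diag(T^4,T^3,T^2,T,1)$.

We realize $\Pi_\infty$ as induced from the lower triangular Borel subgroup. Then $N(\R)$ is the open cell, and every function in $\mathcal C_c^\infty(N(\R))$ extends to a vector of $\Pi_\infty$ vanishing off that cell. Fix a nonzero smooth function $\phi\geqslant0$ with compact support on the Lie algebra of $N(\R)$. We define $\xi_T\in\Pi_\infty$ to be the extension of
\[u\longmapsto\psi_\infty(a_Tua_T^{-1})\,\phi\big(T^{1/2}(u-1)\big).\]

\begin{prop}\label{vectors}
The vectors $\xi_T$ have the following properties.
\begin{enumerate}
\item There is a constant $C_0$ such that $|W_{\xi_T}(a_T)|\gg T^{-C_0}$.
\item For every continuous seminorm $\nu$ there is a constant $C$ such that, for all $r\geqslant0$ and all $Y_1,\dots,Y_r$ in a given bounded subset of $\g$,\[\nu\Big(\prod_{j=1}^r\big(Y_j-2\pi iT\tr(X_0Y_j)\big)\xi_T\Big)\ll_rT^{r/2+C}.\]
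\end{enumerate}
\end{prop}

\begin{proof}
On vectors supported in the open cell, the Whittaker functional is a nonzero multiple of the Jacquet integral $\int_{N(\R)}\xi(u)\psi_\infty(u)^{-1}du$. After the substitution $u\mapsto a_Tua_T^{-1}$, we see that $|W_{\xi_T}(a_T)|$ is a nonzero constant times a real power of $T$ times $\int\phi$. This proves the first property.

Put $S(u)=\sum_iu_{i,i+1}$. An element $Y\in\g$ acts on $\mathcal C_c^\infty(N(\R))$ as $\partial_Y+m_Y$, with $\partial_Y$ a smooth vector field and $m_Y$ a smooth function. The value of $\partial_Y$ at $1$ is the strictly upper triangular part of $Y$, so $(\partial_YS)(1)=\tr(X_0Y)$. Therefore
\[T^{-1/2}\big(Y-2\pi iT\tr(X_0Y)\big)\big(e^{2\pi iTS}b\big)=e^{2\pi iTS}\Big(T^{-1/2}(\partial_Y+m_Y)+2\pi iT^{1/2}\big(\partial_YS-(\partial_YS)(1)\big)\Big)b.\]
In the coordinate $x=T^{1/2}(u-1)$, the operator applied to $b$ on the right has coefficients which are bounded on compact sets, with all their derivatives, uniformly in $T$. So the vector to be estimated is $T^{r/2}e^{2\pi iTS}b(x)$, where $b$ is supported in the support of $\phi$ and has derivatives bounded independently of $T$. On functions with support in a fixed compact subset of $N(\R)$, the seminorm $\nu$ is dominated by a $\mathcal C^d$-norm for some $d$, and we can take $C=d$.
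\end{proof}

From now on our objects may depend on $T$, which tends to infinity through a set of integers.

\begin{definition}
A sequence of numbers is \emph{negligible} if it is $O_r(T^{-r})$ for every $r$. A sequence of elements of $G(\A)$, of rational vectors or of rational subspaces is \emph{moderate} if its heights are at most $T^{O(1)}$. A sequence $\ell$ of linear forms on $\Pi$ is \emph{moderate} if
\[|\ell(g(\xi_\infty\otimes\xi_0))|\leqslant T^{O(1)}\nu(\xi_\infty)\|g\|^A\]
for all $g$ and $\xi_\infty$, with $\nu$ and $A$ fixed. A \emph{test vector at $X$} is a sequence $\xi=g(\xi_T\otimes\xi_0)$, where $g$ is moderate, $g_\infty$ converges in $G(\R)$, and $X$ is the limit of $X_T=g_\infty X_0g_\infty^{-1}$.
\end{definition}

By Lemma \ref{bound}, the forms $U_H$ and $V_L$ are moderate when $H$ and $L$ are. If $\ell$ is moderate and $\xi$ is a test vector, Proposition \ref{vectors} gives
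\begin{equation}\label{localized}
\ell\Big(\prod_{j=1}^r\big(Y_j-2\pi iT\tr(X_TY_j)\big)\xi\Big)\ll_rT^{r/2+O(1)}.
\end{equation}
Here the term $O(1)$ does not depend on $r$, and the estimate is uniform over forms $\ell$ satisfying a common bound.

We shall use two remarks repeatedly. First, a sequence is negligible as soon as each subsequence has a negligible subsequence, so we may always assume that a sequence in a compact set converges. Second, a moderate convergent sequence of rational subspaces or flags can be moved to a fixed one by a moderate sequence in $G(\Q)$ which converges in $G(\R)$. Indeed the limit lies in a standard affine chart, over which there is a polynomial section defined over $\Q$.

The next lemma expresses that the Schwartz function is a cut-off on unipotent characters. Let $R=1+\mathfrak r$ be either $J$ or the unipotent radical of the stabilizer of $\langle e_1,e_2\rangle$. In both cases six elementary matrices $Y_1,\dots,Y_6$ give a basis of $\mathfrak r/\mathfrak r^2$. For $\lambda\in\Q^6$, let $\psi_\lambda$ be the character of $R(\A)$ which is trivial on $1+\mathfrak r^2(\A)$ and satisfies $\psi_\lambda(1+tY_j)=\psi(\lambda_jt)$. We abbreviate $\ell_{\psi_\lambda}$ to $\ell_\lambda$, and put $\lambda(X)=(\tr(XY_j))_j\in\R^6$.

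\begin{lemma}\label{cutoff}
Let $\ell$ be moderate and invariant under $R(\Q)$ and $1+\mathfrak r^2(\A)$, and let $\xi$ be a test vector at $X$. Suppose that $\ell_\lambda(\xi)$ is negligible for every moderate sequence $\lambda$ with $\lambda/T\to\lambda(X)$. Then $\ell(\xi)$ is negligible.
\end{lemma}

\begin{proof}
The vector $\xi$ is fixed by a principal congruence subgroup of level $M\leqslant T^{O(1)}$. Fourier expansion gives $\ell(\xi)=\sum_{\lambda\in M^{-1}\Z^6}\ell_\lambda(\xi)$. As $\ell_\lambda\circ Y_j=2\pi i\lambda_j\ell_\lambda$, we deduce from (\ref{localized}) that
\[|\lambda-T\lambda(X_T)|^r\,|\ell_\lambda(\xi)|\ll_rT^{r/2+O(1)},\]
uniformly in $\lambda$. So the terms with $|\lambda-T\lambda(X_T)|\geqslant T^{2/3}$ have a negligible sum. There are at most $T^{O(1)}$ other terms, and the hypothesis applies to the largest of them.
\end{proof}

\subsection{Approximate invariance}

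\begin{definition}
Let $X\in\g$ be nilpotent and $(L,H)$ be a real flag. Write $L=\R e$ and $H=\ker y$, and put $m_j=yX^je$. We say that $(L,H)$ is \emph{elliptic for $X$} if $m_1=0$ and the polynomial $m_2t^2+m_3t+m_4$ has negative discriminant.
\end{definition}

For a rational flag, let $Z_{L,H}=1+\Hom(\Q^5/H,L)$ be its group of transvections, and let $D^0_{L,H}$ be the coefficient of $D_{L,H}$ for the trivial character of $Z_{L,H}$.

\begin{prop}\label{edge}
Let $\xi$ be a test vector at $X$, and let $(L,H)$ be a moderate sequence of rational flags converging to a flag which is elliptic for $X$. Then $D^0_{L,H}(\xi)$ is negligible.
\end{prop}

\begin{proof}
By (\ref{equivariance}) we may suppose that $(L,H)=(L_0,H_0)$. We apply Lemma \ref{cutoff} with $R=J$. A character of $[J]$ is given by a column $x$ and a row $y$, both indexed by $\{1,2,4\}$:
\[\psi_{(x,y)}(u)=\psi\Big(\sum_ju_{3j}x_j+\sum_jy_ju_{j5}\Big).\]
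We must show that $D_{(x,y)}(\xi)$ is negligible when $(x,y)$ is moderate, $x/T\to(X_{j3})_j$ and $y/T\to(X_{5j})_j$.

Since $X_{53}=m_1=0$, the limit of $yx/T^2$ is $m_2\neq0$. So the line $\Q x$ and the plane $\ker y$ converge to a transverse pair. We move them to $\Q e_4$ and $\langle e_1,e_2\rangle$ by a moderate convergent sequence in the rational group $\GL_3$ on the indices $\{1,2,4\}$, which fixes $D$. After replacing $\xi$ and $X$ by their transforms, we have $x=ae_4$ and $y=b\,{}^te_4$, with $a$ and $b$ moderate and nonzero, and
\[X_{13}=X_{23}=X_{51}=X_{52}=X_{53}=0.\]
Let $X'$ be the upper left $2\times2$ block of $X$. We compute the $(5,3)$ entry of the adjugate of $t-X$ in two ways, from the expression $t^5(t-X)^{-1}$ and as a cofactor:
\[m_2t^2+m_3t+m_4=X_{54}X_{43}\det(t-X').\]
So $X'$ has non-real eigenvalues. Writing $X'_T$ for the same block of $X_T$, it follows that
\[\sigma=4\pi^2T^2\big(4\det X'_T-(\tr X'_T)^2\big)\]
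is positive and $\asymp T^2$ for large $T$.

Put $d=\diag(1,1,a,1,b^{-1})\in G(\Q)$, and $\Phi(h)=D_\theta(hd\xi)$ for $h\in[G_2]^1$. Then $\Phi(1)=D_{(x,y)}(\xi)$, and $\Phi\in\mathcal H$ by Proposition \ref{orthogonality}. The number $\sigma$ is obtained from $\Cas$ by replacing each $Y\in\g$ by $2\pi iT\tr(X_TY)$. Hence $\Cas-\sigma$ is a sum of products of two operators $Y-2\pi iT\tr(X_TY)$, and of single such operators with coefficients $O(T)$. The element $d$ is moderate and commutes with $G_2$. By Lemma \ref{bound}, the forms $D_\theta(hd\,\cdot)$ are moderate, uniformly in $h\in[G_2]^1$. So (\ref{casimir}) and (\ref{localized}) give
\[(\sigma-k_0^2)^r\|\Phi\|_2\leqslant\|(\Cas-\sigma)^r\Phi\|_2\ll_rT^{3r/2+O(1)},\]
and $\|\Phi\|_2$ is negligible.

Finally, $\Phi$ is invariant under a congruence subgroup of level at most $T^{O(1)}$, and its first derivatives are at most $T^{O(1)}$. If $|\Phi(1)|\geqslant T^{-r}$ for infinitely many $T$, then for these $T$ we would have $|\Phi|\geqslant T^{-r}/2$ on a set of measure at least $T^{-O_r(1)}$. This contradicts the bound on $\|\Phi\|_2$.
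\end{proof}

The proposition controls only a constant term of $U_H-V_L$. To compare the full series, we expand along an abelian unipotent radical, and let the auxiliary line depend on the character.

\begin{definition}
Let $X\in\g$ be nilpotent, and $\Lambda$ be a real plane contained in a hyperplane $H$. We say that $(\Lambda,H)$ is \emph{good for $X$} if $\Lambda+X\Lambda$ is a hyperplane different from $H$ and if, with $L$ the line $\{e\in\Lambda:Xe\in H\}$, both $(L,H)$ and $(L,\Lambda+X\Lambda)$ are elliptic for $X$.
\end{definition}

The condition $m_1=0$ is automatic for these two flags. So goodness is an open condition on triples $(X,\Lambda,H)$ with $X$ nilpotent and $\Lambda\subseteq H$.

\begin{prop}\label{plane}
Let $\xi$ be a test vector at $X$. Let $\Lambda\subseteq H\cap H'$ be moderate sequences of rational planes and hyperplanes, such that $(\Lambda,H)$ and $(\Lambda,H')$ converge to pairs which are good for $X$. Then $U_H(\xi)-U_{H'}(\xi)$ is negligible.
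\end{prop}

\begin{proof}
We may suppose that $\Lambda=\langle e_1,e_2\rangle$, and we take $R=1+\Hom(\Q^5/\Lambda,\Lambda)$. The group $R(\Q)$ fixes $V_L$ for every line $L\subseteq\Lambda$, and $U_{H''}$ for every hyperplane $H''\supseteq\Lambda$. The characters of $[R]$ are the $1+Y\mapsto\psi(\tr(\lambda Y))$ with $\lambda\in\Hom(\Lambda,\Q^5/\Lambda)$, and $\lambda(X)$ is the map induced by $X$. By Lemma \ref{cutoff}, it suffices to compare the coefficients for a moderate sequence $\lambda$ with $\lambda/T\to\lambda(X)$.

For large $T$ the map $\lambda$ is injective, so its image is $H_\lambda/\Lambda$ for a hyperplane $H_\lambda$, and $L=\lambda^{-1}(H/\Lambda)$ is a line. The rational flags $(L,H)$ and $(L,H_\lambda)$ are moderate, and they converge to flags which are elliptic for $X$. Let $H''$ be either $H$ or $H_\lambda$. Then $Z_{L,H''}\subseteq R$, and $\psi_\lambda$ is trivial on $Z_{L,H''}(\A)$ because $\lambda(L)\subseteq H''/\Lambda$. Hence
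\[(U_{H''}-V_L)_\lambda(\xi)=\int_{[R]}D^0_{L,H''}(u\xi)\psi_\lambda(u)^{-1}du.\]
In a fixed compact subset of $R(\A)$ covering $[R]$, choose $u$ maximizing the absolute value of the integrand. We may assume that $u_\infty$ converges, say to $u_*$. Then $u\xi$ is a test vector at $u_*Xu_*^{-1}$. As $u_*$ fixes the vectors of $\Lambda$ and the linear forms vanishing on $\Lambda$, the limit of $(L,H'')$ is also elliptic for $u_*Xu_*^{-1}$. So the integral is negligible by Proposition \ref{edge}.

Subtracting the two cases, we find that $(U_H-U_{H_\lambda})_\lambda(\xi)$ is negligible. The hyperplane $H_\lambda$ does not depend on $H$, and the same argument applies to $H'$. Thus $(U_H-U_{H'})_\lambda(\xi)$ is negligible, as required.
\end{proof}

For $g\in G(\A)$, we put $U_T(g)=U(g(\xi_T\otimes\xi_0))$.

\begin{corollary}\label{invariance}
There are a $Z(\R)$-stable neighbourhood $\Omega$ of $1$ in $G(\R)$ and a constant $A$ such that, for every $r$,
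\[U_T(\gamma g)-U_T(g)\ll_rT^{-r}(\|\gamma\|\|g\|)^A\]
for all $\gamma\in G(\Q)$ and $g\in G(\A)$ with $g_\infty\in\Omega$ and $\gamma g_\infty\in\Omega$.
\end{corollary}

\begin{proof}
Let $\Lambda_1=\langle e_1+e_3,\,e_2-e_4\rangle\subseteq H_0$. The matrix $X_0$ sends these two generators to $e_2+e_4$ and $e_3-e_5$. So $\Lambda_1+X_0\Lambda_1$ is the kernel of $(-1,0,1,0,1)$, and the line attached to $(\Lambda_1,H_0)$ is spanned by $e_1+e_3$. The two polynomials to be tested are $t^2+1$ and $2t^2+1$. Hence $(\Lambda_1,H_0)$ is good for $X_0$. Choose a rational plane $\Lambda_2$ with $H_0=\Lambda_1\oplus\Lambda_2$, close enough to $\Lambda_1$ for $(\Lambda_2,H_0)$ to be good as well.

For $\gamma\in G(\R)$ close to $1$ modulo the centre, $H_\gamma=\Lambda_1+\gamma^{-1}\Lambda_2$ is a hyperplane close to $H_0$. We take $\Omega=Z(\R)\Omega_0$, with $\Omega_0$ a compact neighbourhood of $1$ so small that the four pairs
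\[(\Lambda_1,H_0),\qquad(\Lambda_1,H_\gamma),\qquad(\gamma^{-1}\Lambda_2,H_\gamma),\qquad(\gamma^{-1}\Lambda_2,\gamma^{-1}H_0)\]
are good for $g_\infty X_0g_\infty^{-1}$ whenever $g_\infty$ and $\gamma g_\infty$ lie in $\Omega$.

Suppose first that $\gamma$ and $g$ are moderate sequences as in the statement. Multiplying $g$ by an element of $Z(\R)$, we may assume that $g_\infty\in\Omega_0$. We may then assume that $g_\infty$ and the four pairs converge. With $\xi=g(\xi_T\otimes\xi_0)$, the difference in the statement is $U_{\gamma^{-1}H_0}(\xi)-U_{H_0}(\xi)$. It is negligible, by Proposition \ref{plane} applied twice.

Applying this to pairs $(\gamma,g)$ which nearly maximize the difference, we see that for every $B$ the difference is $O_{r,B}(T^{-r})$, uniformly for $\|\gamma\|\|g\|\leqslant T^B$. In all cases it is $O(T^C(\|\gamma\|\|g\|)^{A_0})$ for fixed $C$ and $A_0$, by Lemma \ref{bound}. We conclude by taking $A=A_0+1$ and $B=C+r$.
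\end{proof}

\subsection{A converse theorem}

We can now prove the first main result. The point is that the level and the infinitesimal character stay fixed as $T$ grows, so that the cuspidal spectrum which they allow is finite.

\begin{thm}\label{converse}
Let $\Pi$ be as in Section \ref{notation}, with $\Pi_p$ supercuspidal for some prime $p$. If $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(k_0)$, there is a cuspidal automorphic representation $\Pi'$ of $G(\A)$ such that $\Pi'_\fin\simeq\Pi_\fin$, and such that $\Pi'_\infty$ and $\Pi_\infty$ have the same infinitesimal character.
\end{thm}

\begin{proof}
In this proof the exponent $A$ may change from line to line, but it never depends on $r$.

We first replace $U_T$ by a function which is exactly invariant. Let $\Omega_1$ be a compact neighbourhood of $1$ with $\Omega_1^2\subseteq\Omega$. Choose a measurable set of representatives of $G(\Q)Z(\A)\bs G(\A)$ inside a Siegel set $\mathfrak S\subseteq\SL_5(\R)\times G(\widehat\Z)$. For each representative $x$, rounding the entries of $x_\infty^{-1}$ gives $\gamma_x\in G(\Q)$ with $\gamma_xx_\infty\in\Omega_1$ and $\|\gamma_x\|\ll\|x\|^A$. We set
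\[\Theta_T(\gamma zx)=\omega(z)U_T(\gamma_xx),\qquad\gamma\in G(\Q),\ z\in Z(\A).\]
If $g=\gamma zx$ with $z\in\R_{>0}\widehat\Z^\times$, reduction theory shows that the heights of $x$, $z$ and $\gamma$ are $O(\|g\|^A)$. Moreover $\Theta_T(g)=U_T(\gamma_x\gamma^{-1}g)$. So by Corollary \ref{invariance},
\[\Theta_T(g)=U_T(g)+O_r(T^{-r}\|g\|^A)\quad\text{whenever }g_\infty\in\Omega.\]
Denote right convolution by $\varrho$. For a smooth function $\alpha$ supported in $\Omega_1$, a function $\beta\in\mathcal C_c^\infty(G(\A_\fin))$, and $g_\infty\in\Omega_1$, it follows that
\begin{equation}\label{intertwine}
\varrho(\alpha\otimes\beta)\Theta_T(g)=U\big(g(\Pi_\infty(\alpha)\xi_T\otimes\Pi_\fin(\beta)\xi_0)\big)+O_{r,\beta}\big(\|\alpha\|_1T^{-r}\|g\|^A\big).
\end{equation}

Let $K\subseteq G(\widehat\Z)$ be a principal congruence subgroup fixing $\xi_0$. Let $\beta_0$ be the product of the idempotent of $K$ with the Bernstein projector of the component of $\Pi_p$. It has compact support, fixes $\xi_0$, and is a cuspidal function at $p$. Let $\alpha_T\geqslant0$ be a smooth bump function of mass one on $G(\R)$, rescaled to radius $T^{-c}$ around $1$, where $c$ is a large constant chosen below. We put
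\[\Phi_T=\varrho(\alpha_T\otimes\beta_0)\Theta_T.\]
This is a smooth, $K$-invariant, cuspidal function on $[G]$ with central character $\omega$. Each of its derivatives is at most $T^{O(1)}\|g\|^A$. We recall the basic estimate for such functions \cite[I.2.10--I.2.12]{MW95}: for a suitable finite subset $\mathcal D$ of the enveloping algebra, depending on $A$,
\begin{equation}\label{cuspidal}
\|\Phi\|_2\ll\max_{\delta\in\mathcal D}\ \sup_{x\in\mathfrak S}\ \|x\|^{-A}|\delta\Phi(x)|.
\end{equation}

Next we show that $\Phi_T$ is an approximate eigenfunction. Let $\mathcal I$ be the set consisting of the elements of the centre of the enveloping algebra which kill $\Pi_\infty$, and of the elements of the Hecke algebra of $(G(\A_\fin),K)$ which kill $\xi_0$. For $z\in\mathcal I$ and $\delta\in\mathcal D$, the function $\delta z\Phi_T$ has the form $\varrho(\alpha\otimes\beta)\Theta_T$, where $\beta$ is fixed, $\|\alpha\|_1\leqslant T^{O(1)}$, and the main term of (\ref{intertwine}) vanishes. Every $x\in\mathfrak S$ has a rational translate of height $O(\|x\|^A)$ with real component in $\Omega_1$. So (\ref{intertwine}) and (\ref{cuspidal}) show that
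\begin{equation}\label{quasimode}
\|z\Phi_T\|_2\text{ is negligible for every }z\in\mathcal I.
\end{equation}

On the other hand, $\|\Phi_T\|_2$ is not negligible. The Whittaker coefficient of $U$ is $\xi\mapsto W_\xi(1)$, and $a_T\in P(\Q)$. Let $b_T\in G(\A_\fin)$ be the finite part of $a_T^{-1}$. Then
\[|W_{\xi_T}(a_T)W_{\xi_0}(1)|\leqslant\sup_{u\in[N]}|U_T(ub_T)|.\]
As $N(\Q)$ is dense in $N(\R)$, the space $[N]$ is covered by a compact set whose real part lies in $\Omega_1$. Proposition \ref{vectors} thus gives a moderate sequence $g$ with $g_\infty\in\Omega_1$ and $|U_T(g)|\gg T^{-C_0}$. The first derivatives of $U_T$ near $g$ are at most $T^{O(1)}$. If $c$ is large enough, (\ref{intertwine}) therefore gives $|\Phi_T(g)|\gg T^{-C_0}$. The representative of $g$ in $\mathfrak S$ is moderate. By the bound on the derivatives of $\Phi_T$, the same lower bound holds on a $K$-stable neighbourhood of this representative, of radius $T^{-O(1)}$. Hence
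\begin{equation}\label{lower}
\|\Phi_T\|_2\geqslant T^{-O(1)}\quad\text{for large }T.
\end{equation}

Finally, we decompose the $K$-invariant cuspidal spectrum with central character $\omega$ as the orthogonal sum of the spaces $\pi_\infty\otimes\pi_\fin^K$. Only finitely many of the $\pi$ which occur have their infinitesimal character in a given bounded set. Indeed such a bound leaves finitely many minimal $\mathrm O(5)$-types, and the Casimir operator has discrete spectrum on cusp forms of a given type and level. Let $z_1,\dots,z_5\in\mathcal I$ generate the kernel of the infinitesimal character of $\Pi_\infty$. Then $\sum_i|\pi_\infty(z_i)|^2$ is bounded below by a positive constant, except for the finitely many $\pi$ with the same infinitesimal character as $\Pi$.

Suppose that none of these exceptions has $\pi_\fin\simeq\Pi_\fin$. The Hecke module $\Pi_\fin^K$ is simple and generated by $\xi_0$. So for each exception, no nonzero vector of the finite-dimensional space $\pi_\fin^K$ is killed by the whole annihilator of $\xi_0$. We can therefore enlarge our list to $z_1,\dots,z_l\in\mathcal I$ such that
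\[\sum_{i=1}^l\|z_i\Phi_T\|_2^2\gg\|\Phi_T\|_2^2.\]
This contradicts (\ref{quasimode}) and (\ref{lower}).
\end{proof}

\section{Functoriality for totally real quintic fields}

From now on $F$ is a totally real field of degree five. We first induce a restricted family of characters by means of Theorem \ref{converse}. Base change follows as in the cubic case \cite{JPSS81}, and in turn gives the induction of all characters.

\subsection{$L$-functions of pairs and known results}

Nothing in this subsection is new. The local Langlands correspondence preserves the $L$- and $\varepsilon$-factors of pairs \cite{HT01,H00}, and the global Weil factors are inductive. So for a Hecke character $\chi$ of $F$ and an automorphic representation $\tau$ of $\GL_m(\A)$,
\begin{equation}\label{adjunction}
L(s,I(\chi)\times\tau)=L(s,\tau_F\otimes\chi),\qquad\varepsilon(s,I(\chi)\times\tau)=\varepsilon(s,\tau_F\otimes\chi),
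\end{equation}
and likewise for the contragredients. The central characters of $I(\chi)$ and $\tau_F$ are automorphic, and their Euler products converge absolutely in a half-plane. If $\chi$ is unitary, then $I(\chi)$ is tempered at every place, and $I(\chi)_\infty$ is a unitary principal series because $F$ is totally real.

Dieulefait proves base change for every holomorphic newform of weight at least two, of arbitrary level, to every totally real field \cite{D15}. The lift is cuspidal, and it has the correct local components by Carayol's local-global compatibility \cite{Ca86}. In our notation:

\begin{thm}[Dieulefait]\label{dieulefait}
If $\tau\in\mathcal T(2)$, then $\tau_F$ is a cuspidal automorphic representation.
\end{thm}

We also need the converse theorem of \cite{CPS99}, in the form given in \cite[Theorem 1 and Section 3, Observation]{CPS02}.

\begin{thm}[Cogdell--Piatetski-Shapiro]\label{CPS}
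Let $k$ be a number field, $w$ a finite place of $k$, $\mu$ a Hecke character of $k$, and $n\geqslant3$. Let $\Sigma$ be an irreducible admissible representation of $\GL_n(\A_k)$ with automorphic central character, whose Euler product converges absolutely in a half-plane. Suppose that $L(s,\Sigma\times(\tau\otimes\mu))$ is nice for all cuspidal $\tau$ of rank at most $n-2$ which are unramified at $w$. Then $\Sigma$ agrees outside $w$ with an automorphic representation.
\end{thm}

Every automorphic representation of $\GL_n(\A_k)$ is a constituent of a representation $\sigma_1\times\dots\times\sigma_l$ induced from cuspidal ones \cite{L79}. The $\sigma_i$ are determined by almost all of its local components \cite[Theorem 4.4]{JS81}. When they are all unitary, the induced representation is irreducible, and its parameters are the sums of theirs. We then write it $\sigma_1\boxplus\dots\boxplus\sigma_l$ and call it a \emph{unitary isobaric sum}.

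\begin{lemma}\label{patch}
Suppose that $\Sigma$ satisfies the hypotheses of Theorem \ref{CPS} for two distinct places $w$, with $\mu$ depending on $w$. Suppose also that, for each $\delta>0$, there are infinitely many unramified places $v$ at which its Satake parameters have absolute values in $[q_v^{-\delta},q_v^\delta]$. Then $\Sigma$ is a unitary isobaric sum.
\end{lemma}

\begin{proof}
The two automorphic representations given by Theorem \ref{CPS} have the same cuspidal data $\sigma_i$. If some $\sigma_i$ were the twist of a unitary representation by $|\det|^e$ with $e\neq0$ real, the second hypothesis would fail for $\delta<|e|$. So both representations equal $\sigma_1\boxplus\dots\boxplus\sigma_l$, which therefore agrees with $\Sigma$ everywhere.
\end{proof}

\subsection{The case of a supercuspidal local component}

\begin{prop}\label{special}
Let $\chi$ be a Hecke character of $F$ such that $I(\chi)_p$ is supercuspidal for some prime $p$. Then $I(\chi)$ is cuspidal automorphic.
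\end{prop}

\begin{proof}
We may take $\chi$ unitary. By Theorem \ref{dieulefait} and (\ref{adjunction}), $L(s,I(\chi)\times\tau)$ is the $L$-function of a cuspidal representation of $\GL_2(\A_F)$ for every $\tau\in\mathcal T(2)$, and so it is nice \cite{JL70}. Theorem \ref{converse} gives a cuspidal $\Pi'$ with the same finite components and infinitesimal character as $I(\chi)$.

This infinitesimal character is purely imaginary. So the parameter of $\Pi'_\infty$, like that of $I(\chi)_\infty$, is a sum of five unitary characters of $\R^\times$. Comparing the functional equations of $L(s,\Pi')$ and $L(s,\chi)$, we see that the two parameters have the same $\gamma$-factor. For such a parameter, the poles of $L(s)$ lie in $\mathrm{Re}(s)\leqslant0$ and those of the dual $L(1-s)$ lie in $\mathrm{Re}(s)\geqslant1$. So the $\gamma$-factor determines the $L$-factor, whose poles determine the five characters. Hence $\Pi'\simeq I(\chi)$.
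\end{proof}

\subsection{The general case}

\begin{thm}\label{main}
Let $F$ be a totally real field of degree five.
\begin{enumerate}
\item If $\chi$ is a unitary Hecke character of $F$, then $I(\chi)$ is a unitary isobaric sum.
\item If $\tau$ is a unitary cuspidal representation of $\GL_2(\A)$ or $\GL_3(\A)$, then $\tau_F$ is a unitary isobaric sum.
\end{enumerate}
By twisting, $I(\chi)$ and $\tau_F$ are automorphic without the unitarity assumptions.
\end{thm}

\begin{proof}
We begin with base change, for any unitary isobaric sum $\tau$ of rank three. A transitive subgroup of $S_5$ contains a $5$-cycle, so infinitely many primes $p$ are inert in $F$. Take one, and let $w$ be the place above it. The compact group $\mathfrak o_w^\times$ embeds in the id\`ele class group of $F$. So there is a Hecke character $\mu$ of $F$ whose restriction to $\mathfrak o_w^\times$ is not fixed by $\mathrm{Gal}(F_w/\Q_p)$.

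If $\chi$ is unramified at $w$, then $\Ind_{F_w/\Q_p}(\chi\mu)_w$ is irreducible, as five is prime. Hence $I(\chi\mu)$ is cuspidal by Proposition \ref{special}. By (\ref{adjunction}), $L(s,\tau_F\otimes\chi\mu)$ is a product of $L$-functions of pairs of cuspidal representations of different ranks, so it is nice \cite[Lecture 9]{Co04}. Thus $\tau_F$ satisfies the hypotheses of Theorem \ref{CPS} at every inert place.

At a prime $p$ where $\tau$ is unramified, unitarity implies that its Satake parameters have absolute values $p^{\delta_p},1,p^{-\delta_p}$ for some $\delta_p\geqslant0$. Their sum $a_p$ satisfies $|a_p|\geqslant p^{\delta_p}-2$. The series $\sum_p|a_p|^2p^{-s}$ converges for $s>1$ \cite{JS81}, so $\liminf\delta_p=0$. Lemma \ref{patch} now shows that $\tau_F$ is a unitary isobaric sum.

If $\tau$ has rank two, choose unitary Hecke characters $\mu_1,\mu_2$ of $\Q$ with $\mu_{1,F}\neq\mu_{2,F}$, and put $\Sigma_i=(\tau\boxplus\mu_i)_F$. The unitary isobaric sums $\Sigma_1\boxplus\mu_{2,F}$ and $\Sigma_2\boxplus\mu_{1,F}$ have the same local components, hence the same summands. So $\mu_{1,F}$ is a summand of $\Sigma_1$, and the sum of the others is $\tau_F$. This proves the second assertion.

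Now let $\chi$ be any unitary Hecke character of $F$. Take a prime $p$ which is unramified in $F$ and above which $\chi$ is unramified, and a Dirichlet character $\mu$ ramified at $p$. Let $\tau$ be a unitary cuspidal representation over $\Q$ of rank at most three, unramified at $p$. Then $\tau_F\otimes\chi\mu_F$ is a unitary isobaric sum all of whose summands are ramified above $p$. None of them is a power of the absolute value, so its $L$-function is nice. By (\ref{adjunction}), $I(\chi)$ satisfies the hypotheses of Theorem \ref{CPS} at $p$. It is tempered at every place, and we conclude by Lemma \ref{patch}.
\end{proof}

\begin{corollary}\label{artin}
Each of the following Artin representations over $\Q$ corresponds, at every place, to a cuspidal automorphic representation, and so has an entire $L$-function.
\begin{enumerate}
\item The representation $\rho_4$ with $\Ind_{F/\Q}\mathbf 1=\mathbf 1\oplus\rho_4$, where $F$ is a totally real quintic field whose Galois closure has group $A_5$ or $S_5$.
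\item The representation $\Sym^4\rho$, where $\rho$ is two-dimensional, even, and has projective image $A_5$.
\end{enumerate}
\end{corollary}

\begin{proof}
As $\zeta_F$ has a pole at $s=1$, the trivial character is a summand of the isobaric sum $I(\mathbf 1)$. The sum of the other summands corresponds to $\rho_4$.

In the second case complex conjugation acts by a scalar, so the $A_5$-extension cut out by $\rho$ is totally real. The representation $\Sym^4\rho\otimes(\det\rho)^{-2}$ is the five-dimensional irreducible representation of $A_5$, which is induced from a cubic character of $A_4$. So Theorem \ref{main} applies, with $F$ the fixed field of $A_4$.

In both cases we have a unitary isobaric sum $\pi$ corresponding to an irreducible Artin representation. The partial $L$-function of $\pi\times\pi^\vee$ is then an Artin $L$-function with a simple pole at $s=1$. The order of this pole is the sum of the squares of the multiplicities of the summands of $\pi$ (\cite{JS81}, \cite[Theorem 5.2]{S81}), so $\pi$ is cuspidal.
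\end{proof}

\end{document}
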